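\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theo]{Definition}
\newtheorem{example}[theo]{Example}
\newtheorem{ques}[theo]{Question}
\numberwithin{equation}{section}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\avg}{avg}
\DeclareMathOperator*{\osc}{osc}
\newcommand{\R}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\m}{\mathfrak m}
\newcommand{\X}{\mathcal X}
\newcommand{\ep}{\varepsilon}

\begin{document}

\title[The fundamental group at infinity]{The Fundamental Group at Infinity under Nonnegative Ricci Curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Milnor-Gromov theorem holds at infinity. In a complete noncompact manifold with nonnegative Ricci curvature, every compact set $K$ is enclosed by a hypersurface whose loops generate a virtually nilpotent group in the complement of $K$. In particular, if the manifold is the interior of a compact manifold, then each boundary component has a virtually nilpotent fundamental group. No assumption is made on dimension, volume growth or curvature decay.

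The proof uses random $p$-harmonic functions when volume grows faster than quadratically, and the entropy of the heat kernel otherwise. We close with applications to simply connected manifolds and to four-manifolds.
\end{abstract}

\maketitle

\section{Introduction}

Nonnegative Ricci curvature strongly restricts the loops in a complete noncompact manifold $M$. By Milnor \cite{Mi} and Gromov \cite{Gr}, every finitely generated subgroup of $\pi_1(M)$ is virtually nilpotent. Wei \cite{Wei} and Wilking \cite{Wi} realized all such groups, and the full group need not be finitely generated \cite{BNS25,WY}. These restrictions come from the universal cover, and they say nothing when $M$ is simply connected.

A second line of work asks where the loops are. Sormani \cite{So} proved that they slide out of every compact set unless a double cover of $M$ splits. Sormani and Wei \cite{SW10} introduced the cut-off covering spectrum to measure the holes that do not slide away, and found it to be empty outside this split case. So the one dimensional holes of $M$ are to be found at infinity. There may be more of them at infinity than in $M$ itself, as $S^2\times\R^2$ shows. This leaves the question of which groups can occur there. Milnor's counting argument is not available, because a covering space of $M\setminus K$ is incomplete and its shortest curves may run along the frontier of $K$.

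We show that the conclusion of Milnor and Gromov holds nevertheless.

\begin{theo}\label{main}
Let $M^n$ be a complete noncompact Riemannian manifold with $\Ric\ge0$, and let $K\subset M$ be compact. Then $K$ lies in the interior of a compact connected smooth domain $D$ such that, for each component $\Sigma$ of $\partial D$, the image of
\[
\pi_1(\Sigma)\to\pi_1(M\setminus K)
\]
is virtually nilpotent.
\end{theo}

\begin{theo}\label{tame}
If the interior of a compact manifold $W$ admits a complete metric with $\Ric\ge0$, then every component of $\partial W$ has a virtually nilpotent fundamental group.
\end{theo}

The examples of Wei and Wilking, multiplied by $\R^3$, show that every finitely generated virtually nilpotent group occurs in Theorem~\ref{tame}. Thus these are exactly the groups at infinity of such manifolds. A version for arbitrary ends is given in Corollary~\ref{general}.

The closest earlier work is that of Cucinotta, Magnabosco and Semola \cite{CMS}. They proved that the simplicial volume of $M$ vanishes, which excludes hyperbolic boundaries, for example. Under Euclidean volume growth they also proved that a large annulus has finite fundamental group relative to a slightly larger one. An and Yoon \cite{AY} study contractible four-manifolds with Euclidean volume growth, and Shen and Sormani \cite{ShS} restricted $H_{n-1}(M)$ and $H_{n-2}(M)$. To our knowledge, even a free group at infinity had not been excluded in general [Example~\ref{free}]. In dimension four, Theorem~\ref{tame} leaves only the boundary geometries $S^3$, $S^2\times\R$, $\R^3$ and Nil [Corollary~\ref{four}]. These are the ones found at infinity in the classification of hyperk\"ahler four-manifolds with square integrable curvature \cite{SZ}. Here they are forced by $\Ric\ge0$ alone.

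In Section~\ref{back} we collect the results we use and derive a criterion for nilpotency from the work of Breuillard, Green and Tao [Lemma~\ref{margulis}].

In Section~\ref{super} we prove Theorem~\ref{main} when volume grows faster than quadratically over long ranges of scales. The set $K$ is then too small to influence the gradient of a $p$-harmonic function, provided $p$ is close to $1$. The use of $p$ near $1$ is familiar from nonlinear potential theory \cite{KN,AFM}. Nothing is known in advance about the size of the cover of the end, so we choose the function at random and estimate expectations. This is a form of the mass transport principle \cite{BLPS}.

In Section~\ref{cones} we show that in the remaining case some asymptotic cone is one dimensional or is a flat two dimensional cone [Theorem~\ref{conethm}]. The argument averages Ni's entropy formula \cite{Ni} over all scales. The relation between volume growth and the dimension of asymptotic cones was studied by Ye \cite{Ye}.

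In Section~\ref{flat} we prove Theorem~\ref{main} when such a cone exists. Following an idea of Kapovitch and Wilking \cite{KW}, we carry short loops around the cone without changing their lengths. Section~\ref{appl} contains the proof of Theorem~\ref{tame}, the applications, and two questions.

\section{Background}\label{back}

In Section~\ref{sep} we find connected separating hypersurfaces. Sections~\ref{est} and~\ref{crit} concern the universal cover of the end, and Section~\ref{rcd} concerns asymptotic cones.

\subsection{Separating hypersurfaces}\label{sep}

By Cheeger and Gromoll \cite{CG}, $M$ has at most two ends. If it has two, then $M=\R\times N$ with $N$ closed and $\pi_1(N)$ virtually abelian, and Theorem~\ref{main} holds with $D=[-T,T]\times N$. So until Section~\ref{appl} we assume that $M$ has one end.

Fix $o\in M$, and put $r=d(o,\cdot)$ and $V(t)=\vol B(o,t)$. It suffices to prove Theorem~\ref{main} for a larger set $K$, so we take $K$ to be a closed ball about $o$. Let $E$ be the unbounded component of $M\setminus K$, let $\tilde E$ be its Riemannian universal cover, and let $\Gamma=\pi_1(E)$ be the deck group.

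\begin{lemma}\label{hyper}
For all $t,\ep>0$ there is a compact connected smooth domain $D\supset B(o,t)$ such that $M\setminus D$ and $\partial D$ are connected and $\partial D\subset\{t\le r\le(1+\ep)t\}$.
\end{lemma}

\begin{proof}
Take a compact connected smooth domain between $B(o,t)$ and $B(o,(1+\ep)t)$, and add the bounded components of its complement. If $\partial D$ were disconnected, one of its components would not separate $M$. In the infinite cyclic cover dual to that component, two consecutive lifts of it leave three unbounded complementary pieces. This contradicts \cite{CG}.
\end{proof}

\subsection{Estimates on the cover of the end}\label{est}

The space $\tilde E$ is incomplete, but all the balls we use are relatively compact. The Bishop-Gromov and Poincar\'e inequalities therefore hold on them. So does the resulting Morrey inequality \cite{HK}: on a ball $B$ of radius $s$,
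\begin{equation}\label{morrey}
\osc_{\frac12B}\psi\le C(n)\,s\,\Big(\avg_B|\nabla\psi|^{2n}\Big)^{1/2n}.
\end{equation}

For $\tilde x\in\tilde E$ over $x$ and $g\in\Gamma$ we write
\[
|g|_{\tilde x}=d(\tilde x,g\tilde x),\qquad A(\tilde x,s)=\{g:|g|_{\tilde x}\le s\},
\]
and we use the same notation for other regular covers. A loop at $x$ inside $B(x,s)$ represents a product of elements of $A(\tilde x,2s)$ \cite[Appendix B]{SW10}. If $F\ge0$ is a function on the base, then
\begin{equation}\label{avg}
\avg_{B(\tilde x,s)}F\le3^n\avg_{B(x,s)}F,
\end{equation}
as in \cite{KW}. Indeed, take a fundamental domain over $B(x,s)$ inside $B(\tilde x,s)$. Its translates by $A(\tilde x,2s)$ cover $B(\tilde x,s)$ and lie in $B(\tilde x,3s)$.

Let $1<p<2$. A $p$-harmonic function is $C^1$, and it is smooth where its gradient does not vanish. If $u>0$ is $p$-harmonic on $B(\tilde x,s)$, then by Wang and Zhang \cite{WZ}
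\begin{equation}\label{wz}
|\nabla\log u|(\tilde x)\le C(n,p)/s.
\end{equation}
Nonnegative supersolutions satisfy the weak Harnack inequality \cite{BB}. In particular, if such a function on $B(\tilde x,4)$ equals $1$ on $B(\tilde x,1)$, then it is at least $c(n,p)>0$ on $B(\tilde x,3)$.

\subsection{A criterion for nilpotency}\label{crit}

\begin{theo}[{\cite[Corollary 11.2]{BGT}}]\label{bgt}
For each $L\ge1$ there is an integer $k(L)$ with the following property. Let $G$ be generated by a finite symmetric set $S\ni1$. If a finite set $B\subset G$ satisfies $S^{k(L)}\subset B$ and $|B^2|\le L|B|$, then $G$ is virtually nilpotent.
\end{theo}

The next lemma is the Margulis lemma with one extra generator, which may be long.

\begin{lemma}\label{margulis}
There is $c(n)>0$ with the following property. Suppose $B(\tilde x,10s)$ is relatively compact, $0<\ep\le c(n)s$, and $t\in\Gamma$ satisfies
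\[
|t^{\pm1}gt^{\mp1}|_{\tilde x}\le|g|_{\tilde x}+\ep\qquad\text{for all }g\in A(\tilde x,s).
\]
Then $G=\langle A(\tilde x,\ep),t\rangle$ is virtually nilpotent.
\end{lemma}

\begin{proof}
Let $k=k(2\cdot9^n)$ and $c(n)=1/(2k(k+1))$. Write $A'(a)=A(\tilde x,a)\cap G$, and put
\[
S=A'(\ep)\cup\{t^{\pm1}\},\qquad B=\{t^jg:|j|\le k,\ g\in A'(s/2)\}.
\]
Moving the powers of $t$ to the left in a word conjugates each letter at most $k$ times. Hence $S^k\subset B$, and $B^2\subset\{t^jg:|j|\le2k,\ g\in A'(2s)\}$. Applying Bishop-Gromov to a maximal $s/2$-separated subset of $A'(2s)\tilde x$, we get $A'(2s)\subset A'(s/2)F$ with $|F|\le9^n$. So $B^2\subset\{t^k,t^{-k}\}BF$, and Theorem~\ref{bgt} applies.
\end{proof}

\subsection{Asymptotic cones}\label{rcd}

Let $\X$ be the set of pointed measured Gromov-Hausdorff limits $(X,d,\m,o)$ of $(M,d/R,\vol/V(R),o)$ as $R\to\infty$. This set is compact. Its elements are noncompact $\mathrm{RCD}(0,N)$ spaces, where we take $N=n+1$. We use the calculus of \cite{Gi18}. A \emph{test function} here is a locally Lipschitz function whose Laplacian is in $W^{1,2}_{loc}$. We need the following facts.

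(R1) The splitting theorem holds, including for the measure \cite{Gi13}. There is an integer $k=k(X)\le n$, the essential dimension, such that at almost every point all blow-ups are $\R^k$ with Lebesgue measure \cite{BS}. At almost every point a Lipschitz function $a$ blows up to linear functions of slope $|\nabla a|$ \cite{Ch}. The number $k$ is lower semicontinuous under convergence \cite{Ki}. If $k=1$, then $X$ is a line or a half-line \cite{KL}.

(R2) Test functions satisfy the Bochner inequality \cite{Han}
\[
\Gamma_2(a)\ge\Big(|\Hess a|^2+\frac{(\Delta a-\tr\Hess a)^2}{N-k}\Big)\m,
\]
where $\Gamma_2(a)=\frac12\Delta|\nabla a|^2-\langle\nabla a,\nabla\Delta a\rangle\m$.

(R3) Almost every pair $x,y$ is joined by a unique geodesic $c:[0,1]\to X$. Its unit tangent $e$ is $-\nabla d_y$ on the first half and $\nabla d_x$ on the second. For a test function $a$ and almost every pair, $a\circ c\in W^{2,1}$ and
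\[
(a\circ c)'=d(x,y)\langle\nabla a,e\rangle,\qquad(a\circ c)''=d(x,y)^2\Hess a(e,e).
\]
The first formula also holds at the endpoints. This is the second order differentiation formula of \cite{GT}, localized to individual geodesics as in \cite{De}. For a symmetric tensor $B$ we write $B[x,y]=\int_0^1B(e,e)\circ c\,dt$. The segment inequality gives
\begin{equation}\label{segment}
\int_{B(z,\delta)}\int_{B(z,\delta)}|B[x,y]|\,d\m\,d\m\le C\,\m(B(z,\delta))\int_{B(z,2\delta)}|B|\,d\m.
\end{equation}

(R4) The heat kernel has Gaussian upper and lower bounds, with constants $4\pm\ep$ in the exponent for any $\ep>0$. The upper bounds also hold for its time derivatives and their gradients; see \cite{JLZ} and use the semigroup law. Heat kernels converge when the spaces converge \cite{AHT}.

\section{Faster than quadratic volume growth}\label{super}

\begin{defn}\label{defsuper}
We call $M$ \emph{superquadratic} if, for some $p\in(1,2)$,
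\[
\inf_{1\le t\le R}\ \frac{V(t)}{V(R)}\Big(\frac Rt\Big)^{2p}=0.
\]
\end{defn}

\begin{theo}\label{superthm}
Theorem~\ref{main} holds when $M$ is superquadratic.
\end{theo}

Milnor bounds the number of points of an orbit by the volume of a ball containing them. In place of the ball we use a function on $\tilde E$. It has small total mass, and its logarithm varies slowly along a large piece of the orbit.

\subsection{A Bochner inequality}

\begin{lemma}\label{bochner}
Let $u>0$ be $p$-harmonic, with $1<p<2$. Where $\nabla u\ne0$, put $e=\nabla u/|\nabla u|$, $J=I+(p-2)e\otimes e$ and $\zeta=|\nabla\log u|$. Then
\[
\dv\big(u^pJ\nabla\zeta^{p-1}\big)\ge0.
\]
\end{lemma}

\begin{proof}
Let $v=|\nabla u|$ and $\xi=\log v$. A subscript $e$ denotes the derivative along $e$, and $\nabla^\perp$ is the part of the gradient orthogonal to $e$. Differentiating $\dv(v^{p-2}\nabla u)=0$ gives
\[
\dv(v^pJ\nabla\xi)=v^{p-2}\big(|\Hess u|^2+(p-2)|\nabla v|^2+\Ric(\nabla u,\nabla u)\big).
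\]
Since $|\Hess u|^2\ge v_e^2+2|\nabla^\perp v|^2$, the right side is at least $v^p((p-1)\xi_e^2+p|\nabla^\perp\xi|^2)$. Also $\langle J\nabla\xi,\nabla\xi\rangle=(p-1)\xi_e^2+|\nabla^\perp\xi|^2$. Hence
\[
\dv(J\nabla\xi)\ge-(p-1)^2\xi_e^2.
\]
Next, $J\nabla\log u=(p-1)\zeta e$, and $\dv(v^{p-1}e)=0$ gives $\dv(\zeta e)=\zeta((2-p)\xi_e-\zeta)$. Put $\eta=\log\zeta=\xi-\log u$, so that $\xi_e=\eta_e+\zeta$. Subtracting, we find
\[
\dv(J\nabla\eta)\ge-(p-1)^2\eta_e^2-p(p-1)\zeta\eta_e.
\]
This says that $\dv(u^pJ\nabla\eta)\ge-(p-1)^2u^p\eta_e^2$. The lemma follows, because $\zeta^{p-1}=\exp((p-1)\eta)$ and $\langle J\nabla\eta,\nabla\eta\rangle\ge(p-1)\eta_e^2$.
\end{proof}

\subsection{A random $p$-harmonic function}

Fix $p$ as in Definition~\ref{defsuper}. Let $m\ge100$ be an integer, to be chosen in terms of $n$ and $p$, and put $\tau=1/m$. In this section $C,C_0,C_1$ depend only on $n$ and $p$, while $C_m$ may also depend on $m$.

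Choose $t\le R$ for which the quotient in Definition~\ref{defsuper} has a value $\alpha$ that is very small in terms of $m$. By Bishop-Gromov, $\rho=t/R$ tends to $0$ with $\alpha$. We may assume $K\subset B(o,t/2)$, since raising $t$ to a fixed value changes $\alpha$ by a bounded factor. Rescale so that $R=1$. Then
\begin{equation}\label{small}
K\subset B(o,\rho/2),\qquad\rho<\tau/100,\qquad V(\rho)=\alpha\rho^{2p}V(1).
\end{equation}
Let $\gamma$ be a ray from $o$, and let $\tilde\gamma$ be a lift of $\gamma|_{(\rho,\infty)}$ to $\tilde E$. Put $\tilde x=\tilde\gamma(\tau)$ and $\tilde y=\tilde\gamma(6)$.

Take $D$ from Lemma~\ref{hyper} with radius $\tau$ and $\ep=1/10$. The hypersurface $\partial D$ is connected, meets $\gamma$, and is covered by $C(n)$ balls of radius $\tau/100$. Each of its points is therefore joined to $\gamma(\tau)$ by a path of length at most $C(n)\tau$ in the band $\{\tau/2<r<2\tau\}$. Let $S\subset\Gamma$ be the set of classes of loops at $\gamma(\tau)$ which lie in this band and have length at most $C_1\tau$. For suitable $C_1$, the group $\langle S\rangle$ contains the image of $\pi_1(\partial D)$. The set $S$ is finite and symmetric, and it contains $A(\tilde x,\tau/5)$. We will show that $\langle S\rangle$ is virtually nilpotent.

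Let $\omega=(\omega_g)_{g\in\Gamma}$ be independent random variables in $\{0,1\}$, each equal to $1$ with probability
\[
q=1/|S^m|.
\]
The group acts by $(g\omega)_h=\omega_{g^{-1}h}$. Let $\Omega=E\cap\{r>\rho\}$, with preimage $\tilde\Omega\subset\tilde E$. A random function $u=u_\omega$ on $\tilde\Omega$ is \emph{equivariant} if $u_{g\omega}(gz)=u_\omega(z)$. Expectations of quantities built from such a function are $\Gamma$-invariant, so they descend to $\Omega$.

\begin{lemma}\label{random}
There is an equivariant random function $u:\tilde\Omega\to[0,1]$ such that:
\begin{enumerate}
\item almost surely $u$ is $p$-harmonic on $\{\rho<r<5\}$;
\item almost surely $u(g\tilde x)\ge m^{-C}$ whenever $\omega_g=1$;
\item $\EE\,u(\tilde x)^p\le m^Cq|S|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the equivariant random functions in $W^{1,p}_{loc}(\tilde\Omega)$, with values in $[0,1]$, which vanish on $\{r\ge10\}$ and equal $1$ on $B(g\tilde y,1)$ whenever $\omega_g=1$. Among them minimize
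\[
\mathcal E(u)=\int_\Omega\EE|\nabla u|^p.
\]
Let $\psi=\min\{1,(2-d(\tilde y,\cdot))_+\}$. The function $\max\{\psi\circ g^{-1}:\omega_g=1\}$, taken to be $0$ if there is no such $g$, is a competitor. Its energy is at most $q\vol B(\tilde y,2)$. A minimizer $u$ exists by convexity and weak compactness in $L^p$ of the product of the probability space with a fundamental domain.

Let $\phi\in C_c^\infty(\tilde\Omega)$ and let $\chi$ be a bounded random variable. Then $\sum_g\chi(g^{-1}\omega)\phi(g^{-1}z)$ is equivariant. We add a small multiple of it to $u$ and truncate to $[0,1]$. This preserves the constraints if $\phi$ is supported in $\{r<5\}$, or if the perturbation is nonnegative and supported in $\{r<10\}$. After unfolding the sum, the first variation is
\[
p\,\EE\Big[\chi\int_{\tilde\Omega}\langle|\nabla u|^{p-2}\nabla u,\nabla\phi\rangle\Big].
\]
This proves (1), and shows that $u$ is almost surely a supersolution on $\{r<10\}$. On each component of $\{\rho<r<5\}$, $u$ is positive or identically zero. Where it is positive, (\ref{wz}) gives
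\begin{equation}\label{apriori}
\zeta=|\nabla\log u|\le C_0/r\qquad\text{on }\{2\rho\le r\le4\}.
\end{equation}

If $\omega_g=1$, the weak Harnack inequality gives $u(g\tilde\gamma(4))\ge1/C$. Integrating (\ref{apriori}) along $g\tilde\gamma$ gives (2).

For (3), apply Bishop-Gromov to a chain of $O(\log m)$ balls along $\tilde\gamma$:
\[
\mathcal E(u)\le q\vol B(\tilde y,2)\le qm^C\vol B(\tilde x,\tau/10)\le qm^C|S|\,V(1).
\]
The last step uses $A(\tilde x,\tau/5)\subset S$. The function $U=(\EE u^p)^{1/p}$ on $\Omega$ vanishes for $r\ge10$ and satisfies $|\nabla U|^p\le\EE|\nabla u|^p$. The Poincar\'e inequality on a chain of balls from $\gamma(3)$ to $\gamma(11)$ gives
\[
\avg_{B(\gamma(3),1/100)}U^p\le C\,\mathcal E(u)/V(1).
\]
By (\ref{apriori}), $U(\gamma(\tau))\le m^CU$ on this ball. This proves (3).
\end{proof}

\subsection{The gradient estimate}

At the scale $\tau$, estimate (\ref{apriori}) gives only $\zeta\le Cm$. We now remove the factor $m$, in an averaged sense and with definite probability.

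\begin{lemma}\label{gradient}
If $\alpha$ is small enough in terms of $n$, $p$ and $m$, then $u(\tilde x)\ge m^{-C}$ with probability at least $1/2$.
\end{lemma}

\begin{proof}
On $\{\rho<r<5\}$ put $F=(\zeta^{p-1}-C_0^{p-1})_+$, with $F=0$ on the components where $u$ vanishes. This function is locally Lipschitz and is supported where $\nabla u\ne0$. By (\ref{apriori}) it vanishes on $\{1\le r\le4\}$.

Let $\phi$ be the piecewise linear function of $r$ which is $0$ for $r\le2\rho$ and for $r\ge4$, and is $1$ on $[3\rho,3]$. Choose $0\le\chi\in C_c^\infty(\tilde\Omega)$ with $\sum_g\chi\circ g=1$ over the support of $\phi$. Lemma~\ref{bochner} gives
\[
\int_{\tilde\Omega}u^p\langle J\nabla F,\nabla(\chi\phi^2F)\rangle\le0.
\]
By (\ref{wz}) and the usual Caccioppoli inequality, the integral of $u^p|\nabla F|^2$ over the support of $\chi\phi$ is bounded independently of $\omega$. So we may take expectations. The vector field $\EE[u^pFJ\nabla F]$ is $\Gamma$-invariant and $\sum_g\nabla(\chi\circ g)=0$. Hence the term containing $\nabla\chi$ integrates to zero. The other terms descend to $\Omega$. Since $p-1\le J\le1$, the Cauchy-Schwarz inequality, (\ref{apriori}) and (\ref{small}) give
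\begin{equation}\label{cacc}
\int_\Omega\phi^2\,\EE\big[u^p|\nabla F|^2\big]\le C\int_\Omega|\nabla\phi|^2\,\EE F^2\le C\rho^{-2p}V(3\rho)\le C\alpha V(1).
\end{equation}

Let $T$ be the union of $\tilde\gamma([\tau,2])$ with the lifts at $\tilde x$ of all concatenations of at most $m$ of the loops defining $S$. It lies over $\{\tau/2\le r\le2\}$, and each of its points is joined to $\tilde x$ within $T$ by a path of length at most $C_1+2$. By Bishop-Gromov on small balls, a maximal $\tau/1000$-separated subset of $T$ has at most $C_m$ points. Let $\mathcal B$ be the family of balls of radius $\tau/100$ about these points. By (\ref{avg}), (\ref{cacc}) and Markov's inequality,
\begin{equation}\label{good}
\sum_{B\in\mathcal B}\avg_Bu^p|\nabla F|^2\le C_m\alpha
\end{equation}
with probability at least $9/10$.

With probability at least $1-1/e$, we have $\omega_g=1$ for some $g\in S^m$. So with probability at least $1/2$ this event and (\ref{good}) both occur. Assume that they do.

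Then $u(g\tilde x)\ge m^{-C}$, so (\ref{apriori}) gives $u\ge1/C_m$ on every $B\in\mathcal B$. We may thus drop the weight $u^p$ in (\ref{good}). The function $F$ vanishes on a ball of $\mathcal B$ near $\tilde\gamma(2)$. Chaining the Poincar\'e inequality from that ball gives $\avg_BF^2\le C_m\alpha$ for all $B\in\mathcal B$. Since $\zeta\le Cm$ on these balls, for small $\alpha$ we obtain
\[
\avg_B\zeta^{2n}\le(2C_0)^{2n}+C_m\alpha\le(3C_0)^{2n}.
\]
By (\ref{morrey}), the oscillation of $\log u$ on each $\frac12B$ is at most $C\tau$. A path in $T$ of length at most $C_1$ joins $\tilde x$ to $g\tilde x$. It can be cut into at most $C/\tau$ arcs, each inside one of these half-balls. Hence $u(\tilde x)\ge u(g\tilde x)/C\ge m^{-C}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{superthm}]
Lemma~\ref{gradient} and Lemma~\ref{random}(3) give $m^{-C}\le m^Cq|S|$. After renaming $C$, this is
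\[
|S^m|\le m^C|S|.
\]
For large $m$ there are at least $\frac14\log_2m$ integers $j$ with $\sqrt m\le2^j\le m/2$. For one of them, $|S^{2^{j+1}}|\le2^{4C}|S^{2^j}|$. The constant $C$ does not depend on $m$, so we may choose $m$ with $\sqrt m\ge k(2^{4C})$, and then choose $\alpha$. Theorem~\ref{bgt}, with $B=S^{2^j}$, shows that $\langle S\rangle$ is virtually nilpotent.
\end{proof}

\section{Asymptotic cones under quadratic growth}\label{cones}

The purpose of this section is to prove the following.

\begin{theo}\label{conethm}
If $M$ is not superquadratic, then some $(X,d,\m,o)\in\X$ is of one of these two kinds:
\begin{enumerate}
\item $X$ is a line or a half-line;
\item $X$ is the Euclidean cone with vertex $o$ over a circle or a nondegenerate closed interval, and $\m$ is a multiple of area.
\end{enumerate}
\end{theo}

We compare three quantities, each averaged over all scales: the order of volume growth, the essential dimension, and the Hessian of the logarithm of the heat kernel.

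\subsection{The entropy of the heat kernel}

For $X\in\X$, let $X_s$ be obtained by multiplying distances by $e^{-s}$ and renormalizing the measure. This defines a continuous flow on the compact space $\X$, so there is an invariant probability measure. We write $\langle\Psi\rangle$ for the mean of a function $\Psi$ on $\X$, and $\dot\Psi$ for its derivative along the flow. If $\Psi$ is Borel and $\Psi,\dot\Psi$ are bounded, then $\langle\dot\Psi\rangle=0$.

Let $h_t$ be the heat kernel of $X$ with pole $o$, and let $h=h_1$. Put
\[
f=-2\log h,\qquad\mu=h\m,\qquad H=\Hess f,\qquad\nu=\frac12\int|\nabla f|^2d\mu=\int\Delta f\,d\mu.
\]
By (R4), $h\le Ce^{-r^2/5}$, while $f$, $|\nabla f|$, $\Delta f$ and $|\nabla\Delta f|$ are $O(e^{\ep r^2})$ for each $\ep>0$. By (R2), so are the averages of $|H|^2$ over unit balls. These bounds are uniform on $\X$, and they justify the differentiations and integrations by parts below. The functions on $\X$ that we average are Borel, by (R1) and the convergence of heat kernels.

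\begin{lemma}\label{entropy}
If $M$ is not superquadratic, then $\langle\nu\rangle\le2$. Moreover, on every $X\in\X$,
\[
\int\Big(|H|^2+\frac{(\Delta f-\tr H)^2}{N-k}\Big)d\mu\le\nu-\frac{\dot\nu}2.
\]
\end{lemma}

\begin{proof}
Let $\mathcal I(t)=\int|\nabla\log h_t|^2h_t\,d\m$. With $t=e^{2s}$ we have $\nu(X_s)=2t\,\mathcal I(t)$. This is the $s$-derivative of the entropy $-\int h_t\log h_t\,d\m$. By (R4), the entropy differs from $\log\m(B(o,e^s))$ by a bounded amount. The hypothesis gives $\m(B(o,R))\le C_pR^{2p}$ for $R\ge1$ and each $p\in(1,2)$. Hence $\int_0^L\nu(X_s)\,ds\le2pL+C_p'$. Taking means, and letting $L\to\infty$ and then $p\to1$, we get $\langle\nu\rangle\le2$.

The heat equation gives $\mathcal I'(t)=-2\int h_t\,d\Gamma_2(\log h_t)$. So $\dot\nu=2\nu-2\int h\,d\Gamma_2(f)$, and we apply (R2).
\end{proof}

\subsection{The mean trace of the Hessian}

The field $\nabla f$ carries the heat kernel measure from one scale to the next. In doing so it must, on average, expand $k$-dimensional volume at rate $k$. The next lemma makes this precise. A related comparison of $\Delta$ with $\tr\Hess$ appears in \cite{BGHZ}.

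\begin{lemma}\label{trace}
The function $\theta(X)=\int(k-\tr H)\,d\mu$ has mean zero.
\end{lemma}

\begin{proof}
Let $\phi(a)=(1-a^2)_+^2$ and $0<\delta<1$, and write $d=d(x,y)$. Put
\[
z_\delta(x)=\int\phi(d/\delta)\,d\m(y),\qquad\kappa(x,y)=\frac{|\phi'(d/\delta)|\,d/\delta}{z_\delta(x)},\qquad\Psi_\delta(X)=\int\log(z_\delta h)\,d\mu.
\]
For fixed $\delta$, the function $\Psi_\delta$ is bounded on $\X$. It is unchanged when $\m$ is multiplied by a constant. Passing from $X$ to $X_s$ replaces $\delta$ by $e^s\delta$ and $h$ by $h_{e^{2s}}$. Therefore
\[
\dot\Psi_\delta=\int\big(\delta\,\partial_\delta\log z_\delta+\langle\nabla\log z_\delta,\nabla f\rangle\big)\,d\mu-\nu.
\]
The first term of the integrand is $\int\kappa\,d\m(y)$. For the second, (R3) gives
\[
\langle\nabla d_y,\nabla f\rangle(x)+\langle\nabla d_x,\nabla f\rangle(y)=d\cdot H[x,y].
\]
Integrating by parts in $y$, we obtain
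\[
\langle\nabla\log z_\delta,\nabla f\rangle(x)=-\int\kappa\,H[x,y]\,d\m(y)+\frac1{z_\delta(x)}\int\phi(d/\delta)\,\Delta f(y)\,d\m(y).
\]
As $\delta\to0$, the $\mu$-integral of the last term tends to $\int\Delta f\,d\mu=\nu$. Hence
\begin{equation}\label{psidot}
\dot\Psi_\delta=T_\delta(I-H)+o(1),\qquad\text{where }T_\delta(B)=\iint\kappa\,B[x,y]\,d\m(y)\,d\mu(x)
\end{equation}
and $I$ is the metric tensor.

We claim that $T_\delta(B)\to\int\tr B\,d\mu$ for every symmetric tensor $B\in L^2(e^{-r^2/6}\m)$. By (\ref{segment}), the functionals $T_\delta$ are uniformly bounded on this space. So it suffices to treat $B=\chi\,\nabla a\otimes\nabla a$, where $\chi$ is continuous with compact support and $a$ is a test function. Such tensors span a dense subspace \cite{Gi18}.

By (R3), along the geodesic from $x$ to $y$ the quantity $\langle\nabla a,e\rangle$ differs from $(a(y)-a(x))/d$ by at most $d$ times the average of $|\Hess a|$. Using (\ref{segment}) again, we get
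\[
T_\delta(B)=\int\chi(x)\int\kappa\,\Big(\frac{a(y)-a(x)}d\Big)^2d\m(y)\,d\mu(x)+o(1).
\]
On $\R^k$ the kernel $\kappa$ is radial and has integral $k$. So by (R1), the inner integral tends to $|\nabla a|^2(x)$ for almost every $x$. Dominated convergence proves the claim.

By (\ref{psidot}), $\dot\Psi_\delta\to\theta$ pointwise on $\X$, and the estimates above bound $\dot\Psi_\delta$ uniformly in $\delta$ and $X$. Since $\langle\dot\Psi_\delta\rangle=0$, we get $\langle\theta\rangle=0$.
\end{proof}

\subsection{The flat cone}

\begin{proof}[Proof of Theorem~\ref{conethm}]
By (R1) we may assume that $k\ge2$ on all of $\X$. Lemma~\ref{entropy} gives
\[
\int\Big(|H-I|^2+\frac{(\Delta f-\tr H)^2}{N-k}\Big)d\mu\le\nu-k-\frac{\dot\nu}2+2\theta.
\]
By Lemmas~\ref{entropy} and~\ref{trace}, the right side has mean at most $2-\langle k\rangle$. So there is an $X\in\X$ with
\[
k=2,\qquad H=I,\qquad\Delta f=2.
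\]

\emph{Step 1: $X$ is a metric cone.} By (R3), $f$ is a quadratic polynomial with second derivative $d(x,y)^2$ along almost every geodesic. Taking limits, this holds along some geodesic between any two points. It also follows that
\begin{equation}\label{first}
\langle\nabla f,\nabla d_y^2/2\rangle(x)=f(x)-f(y)+d(x,y)^2/2\qquad\text{for almost all }x,y.
\end{equation}
Subtract a constant so that $\min f=f(v)=0$, and write $|x|=d(v,x)$. The quadratic behavior along geodesics from $v$ gives $f(x)\ge|x|^2/2$. Since $\nabla|\nabla f|^2=2\nabla f$, we have $|\nabla f|^2=2f+b$ for a constant $b\ge0$. Testing $\Delta f=2$ against $(\ep-f)_+$ gives $b\le2\ep$, so $b=0$. Then $\sqrt{2f}$ is $1$-Lipschitz, and hence $f(x)=|x|^2/2$.

For $0<a\le1$, let $x_a$ be the point at distance $a|x|$ from $v$ on the geodesic to $x$. By (\ref{first}), for almost all $x,y$ the function $G(a)=d(x_a,y)^2$ satisfies $aG'=G+a^2|x|^2-|y|^2$. Solving this equation, we find
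\[
d(x_a,y)^2=a^2|x|^2+|y|^2-a\big(|x|^2+|y|^2-d(x,y)^2\big).
\]
Thus $x\mapsto x_a$ extends to a homothety $c_a$ of ratio $a$, and the law of cosines holds.

For a compactly supported Lipschitz function $\psi$, put $\Phi(a)=\int\psi\circ c_a\,d\m$. Then
\[
a\Phi'(a)=\int\langle\nabla f,\nabla(\psi\circ c_a)\rangle\,d\m=-2\Phi(a).
\]
So $(c_a)_*\m=a^{-2}\m$. As $\m$ has full support, $c_a$ is onto. Hence $X$ is the Euclidean cone over its unit sphere $Z$, and $\m$ is homogeneous of degree two. Replacing $X$ by $\lim_{s\to\infty}X_s\in\X$, we may assume $v=o$.

\emph{Step 2: $Z$ is a circle or an interval.} Since $k=2$, the space $Z$ has more than one point. It is a geodesic space. Indeed, points at angle less than $\pi$ are joined by projecting a geodesic of $X$. If the angle $\pi$ occurs, then $X$ splits and $Z$ is the suspension of a nonempty space.

We claim that the interior of each geodesic $\sigma$ of $Z$ is open in $Z$. If not, there are points $z_j\notin\sigma$ converging to an interior point of $\sigma$. Rescale $X$ by $1/d(z_j,\sigma)$ at a nearest point of $\sigma$. The limit contains a flat plane, which comes from the cone over $\sigma$, and a point off that plane. By the splitting theorem its essential dimension is at least three. This contradicts the lower semicontinuity of $k$.

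Consider two geodesics issuing from a point $z\in Z$. If their interiors meet, then by the claim they coincide on their common range. If not, every short path from one to the other passes through $z$, so $z$ is an interior point of a geodesic. Hence every point of $Z$ has a neighborhood which is an interval, and $Z$ is a circle or a closed interval.

\emph{Step 3: the measure is area.} On flat convex subsets of $X$ the Brunn-Minkowski inequality holds. So $\m$ has a log-concave density there \cite{Bo}. By Step 1 this density depends only on the angle. Consider a half-line parallel and close to a ray from $o$. Along it the logarithm of the density is concave and converges to its value on the ray, so it is nondecreasing. Thus the density has a local maximum at every interior angle, and it is constant.
\end{proof}

\section{Ends modelled on a flat cone}\label{flat}

Theorem~\ref{main} follows from Theorems~\ref{superthm} and~\ref{conethm} together with the next result.

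\begin{theo}\label{flatthm}
Theorem~\ref{main} holds when $M$ has an asymptotic cone $X$ of one of the kinds listed in Theorem~\ref{conethm}.
\end{theo}

Let $M_i$ be rescalings of $M$ converging to $X$, so that $K$ shrinks to $o$. By Lemma~\ref{hyper} there are domains $D_i\supset K$ whose connected boundaries $\Sigma_i$ approach the unit sphere of $X$. We will show that the image of $\pi_1(\Sigma_i)$ in $\Gamma$ is virtually nilpotent for some large $i$. We pass to subsequences freely.

If $X$ is a line or a half-line, its unit sphere is finite, so the diameter of $\Sigma_i$ tends to $0$. Then Lemma~\ref{margulis} applies with $t=1$. From now on $X$ is a flat two dimensional cone.

\subsection{Carrying short loops along a flat region}

\begin{lemma}\label{transport}
There is $\eta=\eta(n)>0$ with the following property. Let $Q_i$ be $n$-manifolds with $\Ric\ge0$. Suppose that relatively compact balls $B(x_i,1)\subset Q_i$ converge to the Euclidean unit disc, with a multiple of area as the limit measure. Let $\tilde Q_i\to Q_i$ be regular covers, and let $\tilde x_i$ lie over $x_i$. Then for some $\ep_i\to0$:
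\begin{enumerate}
\item $A(\tilde x_i,\eta)\subset\langle A(\tilde x_i,\ep_i)\rangle$;
\item for each point $z$ of the disc with $|z|\le\eta$, there are points $\tilde z_i\in B(\tilde x_i,|z|+\ep_i)$ whose projections converge to $z$, such that $\big||g|_{\tilde z_i}-|g|_{\tilde x_i}\big|\le\ep_i$ whenever one of these two displacements is at most $\eta$.
\end{enumerate}
\end{lemma}

\begin{proof}
The coordinates of the disc are harmonic. So on $B(x_i,1/2)$ they are uniform and $W^{1,2}$ limits of harmonic maps $u_i=(u_i^1,u_i^2)$ \cite{AH}. The averages of $|\langle\nabla u_i^a,\nabla u_i^b\rangle-\delta_{ab}|$ tend to zero. By Bochner's formula, so do the averages of $|\Hess u_i|^2$ on a smaller ball. By (\ref{avg}), the same holds for the lifts of $u_i$.

We apply the local splitting theorem \cite{CC}, \cite[Section 3]{BNS22}. It shows that balls of a definite radius about $\tilde x_i$ subconverge to a ball in a metric product $\R^2\times Y$, and that the lifts of $u_i$ converge to the projection onto $\R^2$. Limits of deck transformations preserve this projection. Now $(a,y)$ is the only point over $a$ at distance $|a-a'|$ from $(a',y)$. So these limits act on the factor $Y$ alone, and their displacements do not depend on the $\R^2$ coordinate. Choosing $\tilde z_i$ converging to the horizontal translate of $\lim\tilde x_i$ by $z$ gives (2).

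A geodesic of the product with both ends in $\{0\}\times Y$ stays in $\{0\}\times Y$. So the geodesic loops representing $A(\tilde x_i,\eta)$ lie in balls about $x_i$ whose radii tend to zero. This gives (1).
\end{proof}

Let $Y\subset X$ now be a compact connected region with piecewise smooth boundary, disjoint from $o$ and from the boundary of $X$. Let $Y_i\subset M_i$ be the union of the balls about the points corresponding to $Y$, with radius ten times the Gromov-Hausdorff error. Let $\tilde Y_i$ be a component of its preimage in $\tilde E$.

For a small fixed $a>0$, Lemma~\ref{transport}(1) shows that $\langle A(\tilde z,a)\rangle$ is generated by elements whose displacement at $\tilde z$ tends to $0$, uniformly for $\tilde z\in\tilde Y_i$. So for large $i$ this group is locally constant in $\tilde z$. It is therefore a single group $N=N(i)$, which is normal in the stabilizer of $\tilde Y_i$. Furthermore,
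\begin{equation}\label{quot}
\mathrm{Stab}(\tilde Y_i)/N\ \text{ is a quotient of }\ \pi_1(Y).
\end{equation}
This is the $\delta$-homotopy argument of Sormani and Wei \cite{SW01}, \cite[Lemma 3.3]{SW10}. Modulo $N$, a loop in $Y_i$ is determined by a fine chain of points along it. So loops can be copied between $Y$ and $Y_i$. A homotopy in $Y$, restricted to a fine grid, is copied to a grid in $Y_i$ whose squares all represent elements of $N$.

\subsection{The cone over a circle}

Take $Y=\{1/2\le|x|\le2\}$, so that $\Sigma_i\subset Y_i$. Fix $\tilde x\in\tilde Y_i$ over a point approaching the unit circle. Apply Lemma~\ref{transport}(2) a fixed number of times, going once around that circle. We arrive within $o(1)$ of a point $t\tilde x$ with $t\in\Gamma$. By (\ref{quot}), the stabilizer of $\tilde Y_i$ is $\langle N,t\rangle$.

For a fixed $s>0$, we have $|g|_{t\tilde x}=|g|_{\tilde x}+o(1)$ whenever either displacement is at most $s$. Since $|g|_{t\tilde x}=|t^{-1}gt|_{\tilde x}$, this is the hypothesis of Lemma~\ref{margulis}. So $\langle N,t\rangle$ is virtually nilpotent, and it contains the image of $\pi_1(\Sigma_i)$.

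\subsection{The cone over an interval}

Here new loops may appear at the two boundary rays, and we must show that they act as reflections. By a diagonal argument, choose $s_i\to0$ so slowly that the following hold for some $c=c(n)\in(0,1)$.

(a) The discussion of (\ref{quot}) applies to $Y=\{1/2\le|x|\le2,\ d(x,\partial X)\ge s_i^2\}$. This region is simply connected, so $\mathrm{Stab}(\tilde Y_i)=N$.

(b) Let $x_1,x_2\in Y_i$ correspond to the two points of the unit arc at distance $s_i$ from the boundary rays. They have lifts $\tilde x_1,\tilde x_2\in\tilde Y_i$ such that $|g|_{\tilde x_1}=|g|_{\tilde x_2}+o(s_i)$ whenever either displacement is at most $cs_i$. Moreover $A(\tilde x_j,cs_i)\subset N$, and $N$ is generated by elements of displacement $o(s_i)$ at $\tilde x_j$. All of this comes from Lemma~\ref{transport}, applied along the arc.

(c) The hypersurface $\Sigma_i$ lies within $o(s_i)$ of the unit arc. The spaces $(s_i^{-1}M_i,x_j)$ converge to a flat half-plane $P$ with its area measure.

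Put $N_j=\langle A(\tilde x_j,10s_i)\rangle$, which contains $N$. A loop in $\Sigma_i$ can be cut into arcs lying in $Y_i$ and arcs lying in $B(x_j,3s_i)$. The cut points can be chosen so that they are joined to $x_j$ within $Y_i\cap B(x_j,3s_i)$. Hence the image of $\pi_1(\Sigma_i)$ lies in $\langle N_1,N_2\rangle$.

\begin{lemma}\label{reflect}
For large $i$ we have $[N_j:N]\le2$. There is an element $\sigma_j$ with $N_j=\langle N,\sigma_j\rangle$ such that conjugation by $\sigma_j^{\pm1}$ changes $|g|_{\tilde x_j}$ by $o(s_i)$ for all $g\in A(\tilde x_j,c's_i)$, where $c'=c'(n)>0$.
\end{lemma}

\begin{proof}
Rescale by $1/s_i$. Let $Q_i=\tilde E/N$, and let $\hat x_i$ be the image of $\tilde x_j$. Give $Q_i$ the measure lifted from the normalized measure of $M_i$. The spaces $(Q_i,\hat x_i)$ subconverge to a complete space $\hat X$, for which the splitting theorem holds. The covering maps converge to a $1$-Lipschitz map $\pi:\hat X\to P$, under which paths lift with the same length.

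By (a), $\tilde Y_i/N$ projects injectively onto $Y_i$. So $\hat X$ has an open subset $P^0$ which $\pi$ maps isometrically onto the interior of $P$, preserving measure. The frontier of $P^0$ lies over $\partial P$. A line of $P^0$ parallel to the boundary is a line in $\hat X$. Hence $\hat X=\R\times L$ and $P^0=\R\times L^0$, where $L^0\cong(0,\infty)$ is open in $L$.

If $P^0$ is dense, then $\hat X=P$. Otherwise, take a point outside the closure of $P^0$. From it, lift the ray of $P$ that runs perpendicularly away from $\partial P$. The lift cannot enter $P^0$, and its distance from $P^0$ tends to infinity. Thus $L$ has two ends, and it splits. Since $L^0$ is open and one dimensional, $L=\R$. So in this case $\hat X=\R^2$ with its area measure.

Suppose that $l$ points of $Q_i$ over $x_j$ lie within distance $20$ of $\hat x_i$, for infinitely many $i$. Lifting minimizing geodesics from $x_j$ to these points gives
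\[
l\vol B(x_j,T)\le\vol B(\hat x_i,T+20).
\]
Let $i\to\infty$ and then $T\to\infty$. We get $l=1$ if $\hat X=P$, and $l\le2$ if $\hat X=\R^2$. So words of length at most two in the generators of $N_j$ meet at most two cosets $Ng$. It follows that $[N_j:N]\le2$, with equality only if $\hat X=\R^2$.

If $N_j=N$, take $\sigma_j=1$. Otherwise $N$ is normal in $N_j$, and the nontrivial coset gives a point $\hat x_i'$ within distance $10$ of $\hat x_i$. Apply Lemma~\ref{transport}(2) to the cover $\tilde E\to Q_i$, along the segment of $\R^2$ from $\lim\hat x_i$ to $\lim\hat x_i'$. We arrive within $o(1)$ of $\sigma_j\tilde x_j$ for some $\sigma_j\in N_j\setminus N$. The small displacements of elements of $N$ at $\tilde x_j$ and at $\sigma_j\tilde x_j$ then agree up to $o(1)$. By (b), all elements of small displacement at $\tilde x_j$ belong to $N$. This gives the assertion.
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{flatthm}]
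Let $t=\sigma_1\sigma_2$. By Lemma~\ref{reflect} and (b), $t$ satisfies the hypothesis of Lemma~\ref{margulis} at $\tilde x_1$, with $s$ a fixed multiple of $s_i$ and $\ep=o(s_i)$. So $\langle N,t\rangle$ is virtually nilpotent. The group $N$ is normal in $\langle N_1,N_2\rangle$, and the quotient is generated by $\sigma_1$ and $\sigma_2$, which have order at most two in it. Hence $\langle N,t\rangle$ has index at most two in $\langle N_1,N_2\rangle$. So this last group is virtually nilpotent, and it contains the image of $\pi_1(\Sigma_i)$.
\end{proof}

\section{Applications}\label{appl}

In Section~\ref{atinf} we pass from hypersurfaces to the fundamental group at infinity. In Section~\ref{obs} we give some manifolds that are excluded, and in Section~\ref{further} we state what remains open.

\subsection{The fundamental group at infinity}\label{atinf}

Suppose $M$ has one end. Let $K$ be any compact set, and let $E$ be the unbounded component of $M\setminus K$. The domains $D$ constructed above have connected complement and connected boundary $\Sigma$. By van Kampen's theorem,
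\[
\pi_1(E)=\Gamma_{in}*_{\Gamma_\Sigma}\Gamma_{out},
\]
where the three groups are the images of $\pi_1(E\cap D)$, $\pi_1(\Sigma)$ and $\pi_1(M\setminus D)$.

Suppose a subgroup is conjugate into $\Gamma_{in}$ and also into $\Gamma_{out}$. Then it fixes two distinct vertices of the Bass-Serre tree, so it fixes an edge. It is therefore conjugate into $\Gamma_\Sigma$, which is virtually nilpotent.

\begin{proof}[Proof of Theorem~\ref{tame}]
Let $M$ be the interior of $W$. If $M$ has two ends, then $M=\R\times N$, and each end has the virtually abelian fundamental group $\pi_1(N)$. Otherwise choose $K$ with $M\setminus K\cong\partial W\times\R$. Each side of $\Sigma$ contains a slice $\partial W\times\{t\}$. So $\Gamma_{in}$ and $\Gamma_{out}$ both equal $\pi_1(\partial W)$, and the remark above applies.
\end{proof}

In general, the fundamental group at infinity along a ray $\gamma$ is the inverse limit of the groups $\pi_1(M\setminus B(o,t),\gamma(t+1))$.

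\begin{coro}\label{general}
Let $M$ be complete and noncompact with $\Ric\ge0$, and let $K$ be compact. Then every finitely generated subgroup of the image in $\pi_1(M\setminus K)$ of the fundamental group at infinity is virtually nilpotent.
\end{coro}

\begin{proof}
We may assume that $M$ has one end. Represent the generators by loops in $M\setminus K$. Apply Theorem~\ref{main} to the union of $K$ with these loops. The subgroup is conjugate into $\Gamma_{in}$ by the choice of $D$. It is conjugate into $\Gamma_{out}$ because it comes from infinity.
\end{proof}

\subsection{New obstructions}\label{obs}

\begin{example}\label{free}
For $n\ge4$, let $W$ be the boundary connected sum of two copies of $S^{n-2}\times D^2$. It is simply connected, $H_{n-1}(W)=0$, and $H_{n-2}(W)$ is free. Its boundary carries positive scalar curvature and has zero simplicial volume. The interior of each summand has nonnegative sectional curvature. However, $\pi_1(\partial W)$ is free of rank two, so the interior of $W$ has no complete metric with $\Ric\ge0$.
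\end{example}

\begin{coro}\label{four}
Suppose the interior of a compact smooth four-manifold $W$ has a complete metric with $\Ric\ge0$. Then each component of $\partial W$ is modelled on $S^3$, $S^2\times\R$, $\R^3$ or Nil. All four geometries occur for Ricci-flat metrics.
\end{coro}

\begin{proof}
By geometrization, these are the closed three-manifolds with virtually nilpotent fundamental group. They are realized by $\R^4$, by $\R^3\times S^1$, by $\R^2\times T^2$, and by the Tian-Yau metric on the complement of a smooth plane cubic \cite{TY}.
\end{proof}

\begin{example}
Let $C\subset\mathbb{CP}^2$ be a nodal cubic. Like the complement of a smooth cubic, $\mathbb{CP}^2\setminus C$ has a nowhere vanishing holomorphic volume form. Blowing up the node turns $C$ into a cycle of two spheres with self-intersections $5$ and $-1$. So the boundary at infinity is a torus bundle whose monodromy has trace $\pm7$, and its fundamental group has exponential growth. Hence $\mathbb{CP}^2\setminus C$ has no complete Calabi-Yau metric, and indeed no complete Riemannian metric with $\Ric\ge0$.
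\end{example}

\subsection{Further directions}\label{further}

Theorem~\ref{main} controls the loops on certain hypersurfaces. It does not say that every loop far from $K$ can be pushed to infinity while staying away from $K$. In particular we have not settled whether a contractible manifold with $\Ric\ge0$ is simply connected at infinity, a question raised in \cite{CMS}.

\begin{ques}
Is every end of a complete manifold with $\Ric\ge0$ semistable?
\end{ques}

For $\pi_1(M)$, Kapovitch and Wilking \cite{KW} bound the index of a nilpotent subgroup in terms of the dimension. The constants in Section~\ref{super} depend on $p$ as well.

\begin{ques}
Do the groups in Theorem~\ref{tame} have nilpotent subgroups of index at most $C(n)$?
\end{ques}

\end{document}
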